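# Ruelle's theorem for continuous potentials: a criterion, the Bowen class, and the Dyson phase diagram

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible positive operator $L$ on $C(X)$ has a strictly positive continuous eigenfunction if and only if the ratios $\max L^n1/\min L^n1$ are bounded. It follows that the Ruelle–Perron–Frobenius theorem holds for every potential with Bowen's property, which had remained open since Walters' work of 2001. We then determine exactly which ferromagnetic pair potentials have a continuous eigenfunction, and we prove that their half-line and full-line critical temperatures always coincide. This confirms two conjectures of Johansson, Öberg and Pollicott. We also decide, at all parameters but one, whether the Dyson Gibbs measures are $g$-measures. Finally, the Dixmier trace formula for Gibbs measures holds whenever Ruelle's theorem does.

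## 1. Results and earlier work

An *expanding map* will mean a continuous, open, distance-expanding, topologically mixing map $T$ of a compact metric space $X$ with more than one point. This includes mixing one-sided shifts of finite type. After a change of metric it includes all open, mixing, positively expansive maps [PU], such as the Manneville–Pomeau circle maps.

For $\phi\in C(X)$ put $S_n\phi=\sum_{k<n}\phi\circ T^k$ and
$$Lf(x)=\sum_{Tz=x}e^{\phi(z)}f(z).$$
We say that *Ruelle's theorem holds* for $\phi$ if there are $\lambda>0$, a strictly positive $h\in C(X)$ and a probability measure $\nu$ such that
$$\lambda^{-n}L^nf\to\nu(f)\,h\quad\text{uniformly, for every }f\in C(X).$$
Then $Lh=\lambda h$, $L^*\nu=\lambda\nu$, and $\mu=h\nu$ is an equilibrium state. A *continuous eigenfunction* always means a strictly positive one.

Cioletti, Hataishi, Lopes and Stadlbauer [CHLS] prove Ruelle's theorem, with rates, under assumptions on the modulus of continuity of $\phi$. They use it to represent Gibbs measures as Dixmier traces. Their example from statistical mechanics is the Dyson potential with exponent $\alpha>2$, where there is no phase transition. We address the underlying question: for which continuous potentials is Ruelle's theorem true?

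### 1.1 General potentials

A positive linear operator on $C(X)$ has the form $Lf(x)=\int f\,d\kappa_x$. Call it *irreducible* if $\emptyset$ and $X$ are the only closed sets $F$ with $\operatorname{supp}\kappa_x\subset F$ for all $x\in F$.

**Theorem 1.** *Let $X$ be a compact metric space and let $L$ be an irreducible positive operator on $C(X)$ with $L1>0$. Then $L$ has a continuous eigenfunction if and only if*
$$\sup_n\frac{\max L^n1}{\min L^n1}<\infty. \tag{1}$$

A continuous potential has *Bowen's property* [Bow] if there are $\delta,B>0$ such that $|S_n\phi(z)-S_n\phi(z')|\le B$ whenever $d(T^kz,T^kz')\le\delta$ for all $k<n$. This does not depend on the metric.

Ruelle's theorem is classical under summable variations and under Walters' equicontinuity condition [Ru, W75, W78]. Under Bowen's weaker condition, Walters [W01] obtained a bounded measurable eigenfunction. The existence of a continuous one is recorded as open in [JOP25, §1].

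**Theorem 2.** *Ruelle's theorem holds for every expanding map and every continuous potential with Bowen's property.*

### 1.2 Ferromagnetic potentials

Let $\mathbb N=\{0,1,\dots\}$ and let $T$ be the shift on $X=\{-1,1\}^{\mathbb N}$. Let $J(k)\ge0$, $k\ge1$, be summable and not identically zero. For $\beta>0$ put
$$\phi(x)=\beta x_0\sum_{k\ge1}J(k)x_k,\qquad r_i=\sum_{k>i}J(k). \tag{2}$$
The *Dyson potential* is the case $J(k)=k^{-\alpha}$, $\alpha>1$.

Consider the Ising model with formal weight $\exp(\beta\sum_{i<j}J(j-i)\sigma_i\sigma_j)$. Let $\mu^\pm$ be its plus and minus states on $\mathbb Z$, and $\nu^\pm$ those on $\mathbb N$. Put
$$m(\beta)=\mu^+(\sigma_0),\qquad \beta_c=\inf\{\beta:m(\beta)>0\},\qquad \beta_c^{\mathbb N}=\inf\{\beta:\nu^+\ne\nu^-\}.$$
The operator $L^*$ has a unique eigenprobability exactly when $\nu^+=\nu^-$ (see §3).

**Theorem 3.** *For the potential (2) the following are equivalent:*

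1. *$L$ has a continuous eigenfunction;*
2. *Ruelle's theorem holds;*
3. *$\sum_i r_i^2<\infty$ and $\beta<\beta_c$.*

The implication $3\Rightarrow1$ is the main result of Johansson, Öberg and Pollicott [JOP25]; see [EFMV] for the Dobrushin regime. The converse is new. Sharpness of square summability was conjectured in [JOP25], and sharpness of the corresponding Dyson threshold $\alpha=3/2$ in both papers.

**Theorem 4.** *(a) For every $J$ as above, $\beta_c^{\mathbb N}=\beta_c$.*

*(b) For the Dyson model with $1<\alpha\le2$ and $\beta>\beta_c$, the correlations $\langle\sigma_i\sigma_j\rangle$ on $[0,N)$ with free boundary conditions are bounded below by a positive constant independent of $i,j,N$.*

Part (a) was conjectured in [JOP25], after a comparison within a factor $8$ in [JOP19]. Berger, Johansson and Öberg [BJÖ] proved the equality for the Dyson model with $1<\alpha<2$, and posed the case $\alpha=2$ as their Problem 1. They define the critical points through the free random-cluster measure. Part (b) solves the problem in that formulation too.

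An invariant measure on $X$ is a *$g$-measure* if the conditional probability of $x_0$ given $x_1,x_2,\dots$ has a continuous version $g(x)$.

**Theorem 5.** *(a) If $\nu^+=\nu^-$, every equilibrium state of (2) is a $g$-measure.*

*(b) If $J$ is non-increasing and $\nu^+\neq\nu^-$, no equilibrium state of (2) is a $g$-measure.*

For the Dyson model with $\alpha\le2$, the $g$-measure property was known in the Dobrushin regime [FM], and for $\alpha>3/2$, $\beta<\beta_c$ [JOP25]. Its failure was known for $3-\log_23<\alpha<2$ and sufficiently large $\beta$ [BEEL].

For $1<\alpha\le2$ we have $\beta_c<\infty$ [Dy, FS], and for $1<\alpha<2$ we have $m(\beta_c)=0$ [ADS]. So Theorems 3–5 give the following picture for $1<\alpha\le2$.

| | $\beta<\beta_c$ | $\beta=\beta_c$ | $\beta>\beta_c$ |
|---|---|---|---|
| Continuous eigenfunction; Ruelle's theorem | iff $\alpha>3/2$ | no | no |
| Unique eigenprobability; $g$-measure property | yes | yes if $\alpha<2$ | no |

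We do not decide the second row at the single point $\alpha=2$, $\beta=\beta_c$. The application to Dixmier traces is Theorem 6, in §7.

## 2. Proofs of Theorems 1 and 2

The usual proofs of Ruelle's theorem establish equicontinuity. We use semicontinuous envelopes and a maximum principle instead. The envelopes are the half-relaxed limits of Barles and Perthame [BP]. The result is a multiplicative counterpart of the Gottschalk–Hedlund theorem for Markov operators, due to Kornfeld and Lin [KL].

Extend $L$ to bounded Borel functions using the measures $\kappa_x$.

**Proposition 2.1.** *Let $L$ be positive and irreducible. Suppose that Borel functions $u_n$ satisfy $C^{-1}\le u_n\le C$ and $\|Lu_n-u_n\|_\infty\to0$. Then $Lh=h$ for some strictly positive $h\in C(X)$.*

*Proof.* A bounded upper semicontinuous (usc) function is a decreasing limit of continuous functions. Hence $L$ maps bounded usc functions to usc functions. The same holds for lower semicontinuous (lsc) functions.

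Let $U_N$ be the usc envelope of $\sup_{n\ge N}u_n$, and let $\varepsilon_N=\sup_{n\ge N}\|Lu_n-u_n\|_\infty$. For $n\ge N$ we have $u_n\le LU_N+\varepsilon_N$. The right side is usc, so $U_N\le LU_N+\varepsilon_N$. The decreasing limit $\overline u=\lim U_N$ is therefore usc and satisfies $\overline u\le L\overline u$.

In the same way, the lsc envelopes of $\inf_{n\ge N}u_n$ increase to an lsc function $\underline u$ with $L\underline u\le\underline u$. Both functions take values in $[C^{-1},C]$.

The quotient $\overline u/\underline u$ is usc, so it attains its maximum $t$. The function $v=t\underline u-\overline u$ is non-negative and lsc, and $Lv\le v$. Its zero set $F$ is closed and non-empty. If $x\in F$, then $\int v\,d\kappa_x=0$, so $\operatorname{supp}\kappa_x\subset F$. By irreducibility $F=X$.

Thus $h=\overline u=t\underline u$ is both usc and lsc, and $h\le Lh\le h$. ∎

*Proof of Theorem 1.* If $Lh=\lambda h$, then $\lambda^nh/\max h\le L^n1\le\lambda^nh/\min h$. This gives (1).

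Conversely, let $C$ be the supremum in (1). The sequence $\max L^n1$ is submultiplicative and $\min L^n1$ is supermultiplicative. So $\lambda=\lim(\max L^n1)^{1/n}$ satisfies $\min L^n1\le\lambda^n\le\max L^n1$.

Replace $L$ by $L/\lambda$. Then $C^{-1}\le L^n1\le C$ for all $n$, and Proposition 2.1 applies to $u_n=\frac1n\sum_{k<n}L^k1$. ∎

*Proof of Theorem 2.* We use two standard properties of expanding maps [PU]. There is $\theta<1$ such that, for every sufficiently small $\delta>0$:

- If $d(x,y)<\delta$, the inverse branches give a bijection $z\mapsto z'$ from $T^{-n}x$ to $T^{-n}y$ with $d(T^kz,T^kz')\le\theta^{n-k}\delta$ for $k\le n$.
- There is $p$ such that, for every $y$, the set $T^{-p}y$ meets every open ball of radius $\delta$.

Take $\delta$ small enough for Bowen's property. The second property shows that $L$ is irreducible. Given any $x,y$, choose $y_1\in T^{-p}y$ with $d(x,y_1)<\delta$. Then
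$$\|L^p1\|_\infty L^n1(y)\ge L^{n+p}1(y)\ge e^{-p\|\phi\|_\infty}L^n1(y_1)\ge e^{-p\|\phi\|_\infty-B}L^n1(x).$$
So (1) holds, and Theorem 1 gives a continuous $h>0$ with $Lh=\lambda h$.

Define the Markov operator $Qf=L(hf)/(\lambda h)$. Then
$$Q^nf(x)=\sum_{T^nz=x}w_n(z)f(z),\qquad w_n=\lambda^{-n}e^{S_n\phi}\frac{h}{h\circ T^n}. \tag{3}$$
Bowen's property gives $w_n(z')\ge c_1w_n(z)$ for paired preimages, with $c_1>0$ independent of $n$. Put $c=c_1\min w_p$. Passing through $y_1$ as above, for every continuous $F\ge0$ with modulus of continuity $\omega_F$ we get
$$Q^{n+p}F(y)\ge c\,\big(Q^nF(x)-\omega_F(\theta^n\delta)\big)\qquad\text{for all }x,y. \tag{4}$$

Let $f$ be real and continuous. The numbers $A_k=\min Q^kf$ increase to a limit $A$, and $\max Q^kf$ decreases to a limit $A'\ge A$. Apply (4) to $F=Q^kf-A_k$ and let $n\to\infty$. This gives $A-A_k\ge c(A'-A_k)$. Letting $k\to\infty$ gives $A'=A$.

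So $Q^nf$ converges uniformly to a constant $\mu(f)$, and
$$\lambda^{-n}L^nf=hQ^n(f/h)\to\mu(f/h)\,h.$$
Rescale $h$ so that $\mu(1/h)=1$, and put $\nu=h^{-1}\mu$. ∎

## 3. Facts about the Ising model

On a finite set, take couplings $K_{ij}\ge0$ and a field $b$. Let $Z(K,b)$ and $\langle\cdot\rangle_b$ be the partition function and expectation for the weight
$$\exp\Big(\sum_{i<j}K_{ij}\sigma_i\sigma_j+\sum_ib_i\sigma_i\Big).$$
Write $\sigma_A=\prod_{i\in A}\sigma_i$, and $\langle F;G\rangle$ for covariance. We use the following known results. See [FV, Ge] for the classical ones and for basic facts on Gibbs states.

- **Griffiths.** If $b\ge0$, then $\langle\sigma_A\rangle_b\ge0$ and $\langle\sigma_A;\sigma_B\rangle_b\ge0$. So correlations increase with $K$ and $b$. They also increase when spins are frozen at $+1$ or conditioned to be equal, since these are limits of large fields or couplings.
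- **Ginibre** [Gi]. If $|b_i'|\le b_i$ for all $i$, then $\langle\sigma_A\rangle_{b'}\le\langle\sigma_A\rangle_b$. Hence $Z(K,b)/Z(K,b')$ is non-decreasing in $K$, and is at least $1$.
- **FKG.** The measure $\langle\cdot\rangle_b$ increases stochastically with $b$, for fields of any sign.
- **GHS.** For $b\ge0$, $\langle\sigma_i;\sigma_j\rangle_b\le\langle\sigma_i\sigma_j\rangle_0$.
- **Lee–Yang.** If $\operatorname{Re}b_i>0$ for all $i$, then $Z(K,b)\ne0$.
- **Ding–Song–Sun** [DSS, Theorem 1.1]. For any real field $b$ and any field $e\ge0$,
$$\langle\sigma_o\rangle_{b+e}-\langle\sigma_o\rangle_{b-e}\le2\langle\sigma_o\rangle_e.$$
- **Sharpness** [ABF, DT]. If $\beta<\beta_c$, then $\chi=\sum_j\mu^+(\sigma_0\sigma_j)<\infty$. In the other direction, $\beta<\beta_c$ if some finite $S\subset\mathbb Z$ and some $o\in S$ satisfy
$$\beta\sum_{i\in S,\ j\notin S}J(|i-j|)\,\langle\sigma_o\sigma_i\rangle_S<1, \tag{5}$$
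where $\langle\cdot\rangle_S$ is the zero-field model on $S$ with free boundary conditions.
- **Ruelle** [Ru]. If $\sum r_i<\infty$, then $\beta_c=\infty$.

Let $Z_n(b)$ and $\langle\cdot\rangle_{n,b}$ refer to the interval $[0,n)$ with couplings $\beta J(|i-j|)$. Reading the first $n$ symbols of a preimage backwards gives
$$L^n1(x)=Z_n(b(x)),\qquad b_i(x)=\beta\sum_{j\ge0}J(i+j+1)x_j. \tag{6}$$

The ratio $L^nf(x)/L^n1(x)$ is the expectation of $f$ in the half-line model on $[0,n)$ with boundary condition $x$ placed on $[n,\infty)$. If $\nu^+=\nu^-$, the half-line Gibbs state is unique, and therefore
$$L^nf/L^n1\to\nu^+(f)\quad\text{uniformly}. \tag{7}$$
An eigenprobability $\nu$ satisfies $\nu(f)=\nu(L^nf)/\nu(L^n1)$, so (7) forces $\nu=\nu^+$.

Conversely, $\nu^+$ and $\nu^-$ are always eigenprobabilities. Indeed, the finite-volume states $\nu_n^\pm=(L^n)^*\delta_\pm/L^n1(\pm)$ converge to $\nu^\pm$, and $L^*\nu_n^\pm=\nu_n^\pm(L1)\,\nu_{n+1}^\pm$.

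Finally, $0\le\nu^+(\sigma_i)\le m(\beta)$ by Griffiths' inequalities. So $m(\beta)=0$ implies $\nu^+=\nu^-$, and $\beta_c\le\beta_c^{\mathbb N}$.

## 4. Proof of Theorem 3

Put $a_i=\beta r_i$. Then $|b_i(x)|\le a_i$, and $b(x)=a$ for the all-plus sequence. By (6) and Ginibre's inequality, the ratio in (1) is
$$R_n=\frac{Z_n(a)}{\min_xZ_n(b(x))}.$$
Put $V_n=\sum_{i,j<n}a_ia_j\langle\sigma_i\sigma_j\rangle_{n,0}$. Let $\mathbb E$ denote averaging over independent uniform signs $x_j$.

**Step 1: condition 3 implies Ruelle's theorem.** The function $t\mapsto\log Z_n(ta)$ has derivative $0$ at $t=0$. By GHS its second derivative is at most $V_n$ for $t\ge0$. Also $Z_n(b)\ge Z_n(0)$ for every $b$, by Jensen's inequality. Hence
$$R_n\le e^{V_n/2}\le\exp\Big(\frac\chi2\sum_ia_i^2\Big).$$
Theorem 1 gives a continuous eigenfunction $h$, which we normalize by $\nu^+(h)=1$. Applying (7) to $h$ gives $\lambda^{-n}L^n1\to h$ uniformly. Applying (7) to a general $f$ then gives Ruelle's theorem.

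Ruelle's theorem includes the existence of a continuous eigenfunction. It remains to show that $\sup R_n<\infty$ implies condition 3.

**Step 2: if $\sup R_n<\infty$, then $\sum r_i^2<\infty$.** Fix $k$ with $J(k)>0$, and let $I=\{i:\lfloor i/k\rfloor\text{ is even}\}$. If $2k$ divides $n$, the pairs $\{i,i+k\}$ with $i\in I$, $i<n$, partition $[0,n)$. By Ginibre's inequality, deleting all other couplings decreases $Z_n(a)/Z_n(b)$. So for every $b=b(x)$,
$$R_n\ge\prod_{i\in I,\ i<n}\frac{F(a_i,a_{i+k})}{F(b_i,b_{i+k})},\qquad F(s,t)=\cosh s\cosh t+\vartheta\sinh s\sinh t,$$
where $\vartheta=\tanh(\beta J(k))$.

The Taylor coefficients of $F$ are non-negative, so
$$F(a_i,a_{i+k})-F(b_i,b_{i+k})\ge\vartheta(a_ia_{i+k}-b_ib_{i+k})\ge0.$$
Moreover $F(a_i,a_{i+k})\le e^{2a_0}$. Using $\log u\ge1-1/u$ and averaging over $x$, we get
$$\log R_n\ge\vartheta e^{-2a_0}\sum_{i\in I,\ i<n}\big(a_ia_{i+k}-\mathbb E[b_ib_{i+k}]\big).$$
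Each summand equals
$$\beta^2\sum_{\substack{l>i,\ l'>i+k\\ l'\ne l+k}}J(l)J(l')\ \ge\ \beta^2\sum_{l\ge l'>i+k}J(l)J(l')\ \ge\ \tfrac12\beta^2r_{i+k}^2.$$
Thus $\sum_{i\in I}r_{i+k}^2<\infty$. Since $r_i$ is non-increasing, $\sum r_i^2<\infty$.

**Step 3: if $\sup R_n<\infty$, then $\beta<\beta_c$.** We may assume $\sum r_i=\infty$, since otherwise $\beta_c=\infty$. By Step 2,
$$\frac{\mathbb E Z_n(b(x))}{Z_n(0)}=\Big\langle\prod_{j\ge0}\cosh\Big(\beta\sum_{i<n}J(i+j+1)\sigma_i\Big)\Big\rangle_{n,0}\le\exp\Big(\frac12\sum_ja_j^2\Big)<\infty.$$
On the other hand, spin-flip symmetry gives $Z_n(a)/Z_n(0)\ge1+V_n/2$. Therefore $\sup V_n<\infty$.

Let $G(i,j)$ be the increasing limit of $\langle\sigma_i\sigma_j\rangle_{n,0}$, and put $u_i=\sum_jG(i,j)a_j$. We have shown that $\sum a_iu_i<\infty$. Since $\sum a_i=\infty$, some site $o$ has $u_o<1/2$.

Take $S=[0,2o]$. By reflection about $o$, the left side of (5) is
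$$\sum_{i\in S}\langle\sigma_o\sigma_i\rangle_S\,(a_i+a_{2o-i})=2\sum_{i\in S}\langle\sigma_o\sigma_i\rangle_S\,a_i\le2u_o<1.$$
Hence $\beta<\beta_c$. ∎

## 5. Proof of Theorem 4

We first show that an arbitrarily weak multiple of the boundary field produces the full magnetization. We then remove this weak field while slightly increasing $\beta$, along a path on which no magnetization decreases.

The first step adapts the use of analyticity in a boundary field from [MMP]. The second uses an inequality of Lebowitz [Leb], in the spirit of [LP]. Related ingredients appear in Bodineau's theorem on slabs [Bod].

Fix $\beta>\beta_0>\beta_c$, and put $m=m(\beta_0)>0$. Since $\beta_c<\infty$, we have $\sum r_i=\infty$, and in particular every $r_i$ is positive. For $i\in[0,N)$ let
$$\rho_i=r_i+r_{N-1-i}.$$
This is the total coupling of $i$ to $\mathbb Z\setminus[0,N)$.

**Lemma 5.1.** *At inverse temperature $\beta_0$, for every $t>0$, we have $\langle\sigma_i\rangle_{N,t\rho}\to m$ as $\min(i,N-i)\to\infty$.*

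*Proof.* Fix a sequence of pairs $(i,N)$ with $\min(i,N-i)\to\infty$.

First let $t\ge\beta_0$. The field $\beta_0\rho$ is the plus boundary condition in $\mathbb Z$, so $\langle\sigma_i\rangle_{N,t\rho}\ge m$. For an upper bound, freeze the spins outside $[i-l,i+l]$ at $+1$. This gives the plus state on that interval with an extra field $(t-\beta_0)\rho$. The extra field tends to zero there along our sequence. Letting $l\to\infty$ afterwards proves the claim for these $t$.

Now let $t$ be complex with $\operatorname{Re}t>0$. Let $Z^\pm(t)$ be the partition function restricted to $\sigma_i=\pm1$. The Lee–Yang theorem, applied to the other spins, gives $Z^+(t)\neq0$. Applied with an additional field $w$ at $i$, it gives
$$e^wZ^+(t)+e^{-w}Z^-(t)\ne0\qquad\text{whenever }\operatorname{Re}w\ge0.$$
So $q=Z^-/Z^+$ is holomorphic on the right half-plane, and $|q|<1$ there.

For real $t\ge\beta_0$ we know that $q(t)\to(1-m)/(1+m)$. By Vitali's theorem this holds on the whole half-plane. The lemma follows because $\langle\sigma_i\rangle=(1-q)/(1+q)$. ∎

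The next lemma is the infinitesimal form of Lebowitz's inequality.

**Lemma 5.2.** *In a finite ferromagnet with non-negative field, for all sets $O,A,B$,*
$$\langle\sigma_O;\sigma_A\sigma_B\rangle\ge\big|\langle\sigma_B\rangle\langle\sigma_O;\sigma_A\rangle-\langle\sigma_A\rangle\langle\sigma_O;\sigma_B\rangle\big|.$$

*Proof.* Take an independent copy $\sigma'$ and put $\tau_i=\sigma_i\sigma_i'$. Given $\tau$, the spins $\sigma$ form a ferromagnet with couplings $K_{ij}(1+\tau_i\tau_j)$ and field $b_i(1+\tau_i)\ge0$. By Griffiths' inequality,
$$(\sigma_O-\sigma'_O)(\sigma_A-\sigma'_A)(\sigma_B+\sigma'_B)=\sigma_O\sigma_A\sigma_B(1-\tau_O)(1-\tau_A)(1+\tau_B)$$
has non-negative expectation. Half of that expectation is
$$\langle\sigma_O;\sigma_A\sigma_B\rangle+\langle\sigma_B\rangle\langle\sigma_O;\sigma_A\rangle-\langle\sigma_A\rangle\langle\sigma_O;\sigma_B\rangle.$$
Exchanging $A$ and $B$ gives the other sign. ∎

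By taking limits, Lemma 5.2 remains true when some spins are frozen at $+1$ or conditioned to be equal.

### Proof of part (a)

Put $c=m/2$ and $\varepsilon=c^2(\beta-\beta_0)$. For $0\le s\le\varepsilon$, consider the model on $\mathbb N$ with weight
$$\exp\Big(\big(\beta_0+s/c^2\big)\sum_{0\le i<j}J(j-i)\sigma_i\sigma_j+(\varepsilon-s)\sum_ir_i\sigma_i\Big), \tag{8}$$
in which all spins outside $[\ell,N)$ are frozen at $+1$. Terms involving only frozen spins are omitted. Let $m_i(s)=\langle\sigma_i\rangle$.

**Starting point.** We claim that $\ell$ can be chosen so that $m_i(0)>c$ for all $i$ and all $N>\ell$.

If only $[N,\infty)$ is frozen, the field on $[0,N)$ at $s=0$ is at least $\min(\varepsilon,\beta_0)\rho$. By Lemma 5.1 there is $\ell$ such that the magnetization at $i$ exceeds $c$ whenever $i\ge\ell$ and $N-i\ge\ell$. Decreasing $N$ and freezing $[0,\ell)$ can only increase magnetizations. This proves the claim.

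**Monotonicity.** Suppose that all $m_i(s)\ge c$ at some $s$. Fix a site $o$ and put $f_i=\langle\sigma_o;\sigma_i\rangle/m_i$. Then $f_i\ge\langle\sigma_o;\sigma_i\rangle\ge0$, and $f_i=0$ for $i\ge N$. Lemma 5.2 gives
$$\langle\sigma_o;\sigma_i\sigma_j\rangle\ge c^2|f_i-f_j|.$$
Differentiating in $s$, we obtain
$$m_o'(s)\ge\sum_{k\ge1}J(k)\sum_{i\ge0}|f_i-f_{i+k}|-\sum_ir_if_i.$$
For each $k$, telescoping gives $\sum_{i\ge0}|f_i-f_{i+k}|\ge\sum_{i<k}f_i$. Also
$$\sum_kJ(k)\sum_{i<k}f_i=\sum_ir_if_i.$$
Hence $m_o'(s)\ge0$.

There are finitely many unfrozen spins, and their magnetizations start strictly above $c$. None can decrease while all are at least $c$. So they remain above $c$ on all of $[0,\varepsilon]$.

**Conclusion.** At $s=\varepsilon$, the model (8) is $\nu_N^+$ at inverse temperature $\beta$, conditioned on $A=\{\sigma_0=\dots=\sigma_{\ell-1}=1\}$. Letting $N\to\infty$ gives $\nu^+(\sigma_i\mid A)\ge c$ for every $i$.

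The state $\nu^+$ is extremal, hence tail trivial. Therefore $\nu^+(\sigma_i\mid A)-\nu^+(\sigma_i)\to0$ as $i\to\infty$. It follows that $\liminf\nu^+(\sigma_i)\ge c$, so $\nu^+\ne\nu^-$. Since $\beta>\beta_c$ was arbitrary, $\beta_c^{\mathbb N}=\beta_c$. ∎

### Proof of part (b)

Now $J(k)=k^{-\alpha}$. All sites lie in $[0,N)$, and we may assume that $N$ is large. Put $H=\sum_i\rho_i$, which tends to infinity with $N$. We replace the weak field by a weak mean-field coupling. The following lemma replaces the telescoping step.

**Lemma 5.3.** *Let $C_\alpha=2+4/(\alpha-1)$. Every pseudometric $D$ on $[0,N)$ satisfies*
$$\frac1H\sum_{i<j}\rho_i\rho_jD(i,j)\le C_\alpha\mathcal E,\qquad\text{where }\ \mathcal E=\sum_{i<j}J(j-i)D(i,j).$$

*Proof.* By the triangle inequality, the left side is at most $\sum_i\rho_iD(i,z)$ for every site $z$.

Fix $k$. From each site $i<k$, move to the right in steps of length $k$ until reaching a site at distance less than $k$ from $z$. Then jump to $z$. Different $i$ lie in different residue classes modulo $k$, so
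$$\sum_{i<k}D(i,z)\le\sum_{j<N-k}D(j,j+k)+\sum_{j:\,|j-z|<k}D(j,z).$$
Multiplying by $J(k)$ and summing over $k$ gives
$$\sum_ir_iD(i,z)\le\mathcal E+\sum_jr_{|j-z|}D(j,z).$$
For $1\le l<N$ we have $r_l\le l^{1-\alpha}/(\alpha-1)\le NJ(l)/(\alpha-1)$. So the average of the right side over $z$ is at most $(1+2/(\alpha-1))\mathcal E$. Adding the reflected inequality proves the lemma. ∎

Put $c=m^2/4$ and $\varepsilon=c^2(\beta-\beta_0)/C_\alpha$. For $0\le s\le\varepsilon$, consider the zero-field model with couplings
$$K_{ij}(s)=\big(\beta_0+C_\alpha s/c^2\big)J(|i-j|)+(\varepsilon-s)\rho_i\rho_j/H.$$

**Starting point.** By Gaussian integration, the model at $s=0$ is a mixture of the models $\langle\cdot\rangle_{N,t\rho}$ at $\beta_0$. The density of $t\in\mathbb R$ is proportional to
$$P(t)=e^{-Ht^2/(2\varepsilon)}Z_N(t\rho).$$
Let $t_0=\varepsilon m/8$. By Lemma 5.1 and Griffiths' inequalities, there is $\ell$ such that $\langle\sigma_i\rangle_{N,t\rho}\ge3m/4$ for all $t\ge t_0$ and $\ell\le i<N-\ell$. For large $N$ it follows that
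$$\frac{d}{dt}\log Z_N(t\rho)\ge\frac{mH}2\qquad(t\ge t_0).$$
Consequently $P(t)\ge e^{Hmt_0/4}Z_N(t_0\rho)$ on $[2t_0,3t_0]$, whereas $P(t)\le Z_N(t_0\rho)$ on $[-t_0,t_0]$. So $|t|\ge t_0$ with probability at least $1/2$ for large $N$. This gives
$$\langle\sigma_i\sigma_j\rangle\ge\tfrac12(3m/4)^2>c\qquad(\ell\le i,j<N-\ell).$$

From now on condition on the event
$$\Gamma=\{\sigma_0=\dots=\sigma_\ell\}\cap\{\sigma_{N-1-\ell}=\dots=\sigma_{N-1}\}.$$
Then all two-point functions exceed $c$ at $s=0$.

**Monotonicity.** Suppose that all two-point functions are at least $c$ at some $s$. Fix a pair of sites $O$, and put
$$f_{ij}=\frac{\langle\sigma_O;\sigma_i\sigma_j\rangle}{\langle\sigma_i\sigma_j\rangle},\qquad D(i,j)=\max_z|f_{iz}-f_{jz}|.$$
Then $D$ is a pseudometric, and
$$c^2D(i,j)\le\langle\sigma_O;\sigma_i\sigma_j\rangle\le D(i,j).$$
The first inequality is Lemma 5.2 with $\sigma_A=\sigma_i\sigma_z$ and $\sigma_B=\sigma_j\sigma_z$. The second follows by taking $z=j$. By Lemma 5.3,
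$$\frac d{ds}\langle\sigma_O\rangle\ge C_\alpha\mathcal E-\frac1H\sum_{i<j}\rho_i\rho_jD(i,j)\ge0.$$
As in part (a), we conclude that $\langle\sigma_i\sigma_j\mid\Gamma\rangle_{N,0}\ge c$ at inverse temperature $\beta$, for all $i,j$.

**Conclusion.** The indicator $1_\Gamma$ is a product of $2\ell$ factors $(1+\sigma_k\sigma_{k+1})/2$. It is thus an average of $4^\ell$ monomials $\sigma_B$, one of which is $1$. In the free model at $\beta$, Griffiths' inequalities give
$$\langle1_\Gamma\rangle\ge4^{-\ell},\qquad\langle\sigma_B\rangle\ge(\tanh\beta)^{2\ell},\qquad\langle\sigma_i\sigma_j\rangle\ge\langle\sigma_B\rangle\langle\sigma_i\sigma_j\sigma_B\rangle.$$
Averaging over $B$ yields
$$\langle\sigma_i\sigma_j\rangle_{N,0}\ge(\tanh\beta)^{2\ell}\langle\sigma_i\sigma_j1_\Gamma\rangle_{N,0}\ge c\,4^{-\ell}(\tanh\beta)^{2\ell}.$$
This bound is independent of $i,j,N$. ∎

By the Edwards–Sokal coupling and monotonicity in the domain, the free random-cluster measure on $\mathbb N$ therefore connects $0$ to each site with probability bounded below. So it has an infinite cluster with positive probability whenever $\beta>\beta_c$. For $\beta<\beta_c$ there is no infinite cluster even on $\mathbb Z$. This solves [BJÖ, Problem 1].

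## 6. Proof of Theorem 5

The equilibrium states of (2) are the restrictions to $\mathbb N$ of the translation-invariant Gibbs states on $\mathbb Z$ [Ge]. With $b(x)$ as in (6), put
$$M_n^\pm(x)=\langle\sigma_0\rangle_{n,\,b(x)\pm e},\qquad e_i=\beta r_{n-1-i}.$$
After reflection, this is the expected spin at $-1$, given $x$ on $\mathbb N$ and the constant configuration $\pm1$ to the left of $-n$.

The functions $M_n^\pm$ are continuous. By FKG they are increasing in $x$, and they have monotone limits $M_n^+\downarrow M^+$ and $M_n^-\uparrow M^-$. Every Gibbs state $\mu$ on $\mathbb Z$ satisfies
$$M^-(x)\le\mu(\sigma_{-1}\mid\sigma_{\mathbb N}=x)\le M^+(x)\qquad\mu\text{-almost everywhere}. \tag{9}$$

### Proof of part (a)

The Ding–Song–Sun inequality gives
$$0\le M_n^+(x)-M_n^-(x)\le2\nu_n^+(\sigma_0)\to2\nu^+(\sigma_0)=0,$$
uniformly in $x$. So $M^+=M^-$ is continuous. By (9) and translation invariance, we can take $g(sx)=(1+sM^+(x))/2$, where $sx$ is the sequence $x$ preceded by the symbol $s$. ∎

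### Proof of part (b)

Suppose that $\nu^+\ne\nu^-$, so that $m(\beta)>0$. Suppose also that some equilibrium state $\mu$ is a $g$-measure. Since $\mu$ has full support and $|M^\pm|\le\tanh(2\beta r_0)$, (9) shows that $g$ is strictly positive. Write $g(sx)=(1+sM(x))/2$, with $M$ continuous.

As in [BEEL], the contradiction will arise at the alternating sequence $y_j=(-1)^j$.

**Step 1: $\mu^+$ and $\mu^-$ are $g$-measures for the same $g$.** The DLR equations and $\sum_{i<n}r_i=o(n)$ give
$$\log\mu[x_0\dots x_{n-1}]=S_n\phi(x)-\log Z_n(0)+o(n)$$
uniformly in $x$. By continuity of $\log g$, the left side also equals $S_n\log g(x)+o(n)$ uniformly.

So $\phi-\log g$ has the same integral against every invariant probability measure. Hence $\phi$ and $\log g$ have the same equilibrium states. By Ledrappier's theorem [Led], the equilibrium states of $\log g$ are exactly the $g$-measures for this $g$.

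**Step 2: $M=M^\pm$ holds $\mu^\pm$-almost everywhere.** This is an instance of the global specification of Fernández and Pfister [FP]; here is a direct proof.

Let $\mu_n^+$ be the plus state on $[-n,n)$. It stochastically dominates $\mu^+$, so
$$\mu_n^+(\sigma_{-1})=\int M_n^+\,d\mu_n^+\ge\int M_n^+\,d\mu^+\ge\int M^+\,d\mu^+.$$
Letting $n\to\infty$ shows that the upper bound in (9) is an equality $\mu^+$-almost everywhere. Step 1 now gives the claim. The minus case is symmetric.

**Step 3: $M^+(y)=M^-(y)$.** Put $D_k(x)=\sum_{j\le k}(x_j-y_j)$ and
$$E_n=\{x:\ x_j=y_j\text{ for }j<n,\ \ D_k(x)\ge0\text{ for all }k\}.$$
Since $\mu^+$ is ergodic and $m(\beta)>0$, we have $D_k(x)\to+\infty$ for $\mu^+$-almost every $x$. Any such $x$ can be moved into $E_n$ by changing finitely many coordinates: replace it by $y$ on $[0,n)$, and by $+1$ on a sufficiently long interval after that. There are countably many finite changes, and they preserve the null sets of a Gibbs state. So $\mu^+(E_n)>0$.

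For $x\in E_n$, summation by parts gives
$$\sum_{j\le K}J(i+j+1)(x_j-y_j)=\sum_{k<K}D_k\big(J(i+k+1)-J(i+k+2)\big)+D_KJ(i+K+1)\ge0,$$
because $J$ is non-increasing. Thus $b(x)\ge b(y)$, and $M^+(x)\ge M^+(y)$ by FKG.

By Step 2 we can choose $x^{(n)}\in E_n$ with $M(x^{(n)})=M^+(x^{(n)})$. Since $x^{(n)}\to y$, continuity gives $M(y)\ge M^+(y)$. The same argument with $\mu^-$ and the condition $D_k\le0$ gives $M(y)\le M^-(y)$. As $M^-\le M^+$, the claim follows.

**Step 4: contradiction.** The alternating series bound gives $|b_i(y)|\le\beta J(i+1)$. So $W(\sigma)=\sum_ib_i(y)\sigma_i$ is continuous. The half-line plus and minus states in the field $b(y)$ are therefore
$$\tilde\nu^\pm=e^W\nu^\pm/\nu^\pm(e^W).$$
They are distinct because $\nu^+\ne\nu^-$. They satisfy $\tilde\nu^\pm(\sigma_0)=M^\pm(y)$.

Couple them so that $\sigma^+\ge\sigma^-$. By Step 3, $\sigma_0^+=\sigma_0^-$ almost surely. The DLR equation at site $i$ reads
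$$\tilde\nu^\pm(\sigma_i)=\tilde\nu^\pm\Big(\tanh\Big(b_i(y)+\beta\sum_{j\ne i}J(|i-j|)\sigma_j\Big)\Big).$$
We have $J(1)>0$, and $\tanh$ is strictly increasing. So $\sigma_i^+=\sigma_i^-$ almost surely implies $\sigma_{i+1}^+=\sigma_{i+1}^-$ almost surely. By induction $\tilde\nu^+=\tilde\nu^-$, a contradiction. ∎

## 7. Dixmier traces

Let $T$ be an expanding map, let $\lambda$ be the spectral radius of $L$, and put $\psi=\phi-\log\lambda$. We use Sharp's construction in the form given in [CHLS].

Fix $x,y$ with $d(x,y)<\delta$, and pair their preimages $z,z'$ as in §2. The Hilbert space has one summand $\mathbb C^2$ for each pair $(n,z)$ with $n\ge1$ and $T^nz=x$. On that summand,
$$\pi(f)=\begin{pmatrix}f(z)&0\\0&f(z')\end{pmatrix},\qquad\mathcal D=e^{-S_n\psi(z)}\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

**Theorem 6.** *Suppose that Ruelle's theorem holds for $\phi$, and let $\mathfrak h$ be the entropy of $\mu=h\nu$. Then $\mathfrak h>0$, and for every $f\in C(X)$ and every Dixmier trace,*
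$$\operatorname{Tr}_\omega\big(\pi(f)|\mathcal D|^{-1}\big)=\frac{2h(x)}{\mathfrak h}\int f\,d\nu.$$

In particular, the formula holds for all Bowen potentials, and for the Dyson potential with $\alpha>3/2$ and $\beta<\beta_c$.

*Proof.* Define $Q$ and $w_n$ by (3). For some $p$, every point has at least two preimages under $T^p$, so $\max w_p<1$. Hence $S_n\psi\le C-cn$ for some $c>0$. Since $\mu$ is an equilibrium state, $\mathfrak h=-\mu(\psi)\ge c$.

Let $(X_n)$ be the Markov chain with kernel $Q$ started at $x$. Put $\Psi_n=\sum_{k=1}^n\psi(X_k)=S_n\psi(X_n)$. For $j\le k$,
$$\big|E[(\psi(X_j)+\mathfrak h)(\psi(X_k)+\mathfrak h)]\big|\le\|\psi+\mathfrak h\|_\infty\,\|Q^{k-j}(\psi+\mathfrak h)\|_\infty.$$
The right side tends to zero as $k-j\to\infty$. Hence $\Psi_n/n\to-\mathfrak h$ in $L^2$.

By (3),
$$\varepsilon\sum_{n\ge1}\sum_{T^nz=x}f(z)e^{(1+\varepsilon)S_n\psi(z)}=h(x)\int_0^\infty E\Big[\frac fh(X_{\lceil t/\varepsilon\rceil})\,e^{\varepsilon\Psi_{\lceil t/\varepsilon\rceil}}\Big]\,dt.$$
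As $\varepsilon\downarrow0$, the integrand tends to $\mu(f/h)e^{-t\mathfrak h}$. It is bounded by a constant times $e^{-ct}$. So the expression tends to $h(x)\nu(f)/\mathfrak h$.

Replacing $f(z)$ by $f(z')$ does not change this limit, because their difference tends to zero uniformly as $n\to\infty$. For $f>0$, replacing $f$ by $f^{1+\varepsilon}$ does not change it either. Thus the positive operator $A=\pi(f)|\mathcal D|^{-1}$ satisfies
$$\varepsilon\operatorname{Tr}A^{1+\varepsilon}\to2h(x)\nu(f)/\mathfrak h.$$
Hölder's inequality with $\varepsilon=1/\log N$ shows that the $N$ largest eigenvalues of $A$ sum to $O(\log N)$. The Hardy–Littlewood theorem [Co, IV.2, Proposition 4] then identifies the limit with $\operatorname{Tr}_\omega A$. The case of general $f$ follows by linearity. ∎
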